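\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ol}{\mathcal{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sub}[1]{\bigskip\noindent{\it #1}\par\noindent}

\newtheorem*{MainA}{Theorem A}
\newtheorem*{MainB}{Theorem B}
\newtheorem*{CorA1}{Corollary A.1}
\newtheorem*{CorA2}{Corollary A.2}
\newtheorem*{Cassels}{Lech--Cassels Theorem}
\newtheorem*{Poonen}{Bell--Poonen Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Regularity and Nonregularity of Groups of Birational Transformations of the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the three maps $(x+1,y)$, $(y,x)$ and $(x,xy)$ generate a subgroup of the plane Cremona group which is not isomorphic to a group of automorphisms of any algebraic variety of characteristic zero, whatever its dimension. Thus the nonlinearity of the plane Cremona group persists, for one finitely generated subgroup, when the groups $\GL(N,K)$ are replaced by all the groups $\Aut\,X$. We also give a finitely generated group of automorphisms of an affine surface which embeds in none of the groups $\Aut\,K^N$ of polynomial automorphisms in characteristic zero.
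\end{abstract}

\section*{Introduction}

Throughout, $K$ denotes a field of characteristic zero. An {\it algebraic scheme} is a separated scheme $X$ of finite type over $K$, and $\Aut\,X$ is the group of its $K$-automorphisms. Let us call an abstract group

\smallskip
{\it linear} if it embeds in some $\GL(N,K)$,

{\it polynomial} if it embeds in some group $\Aut\,K^N$ of polynomial automorphisms,

{\it regular} if it embeds in $\Aut\,X$ for some algebraic scheme $X$.
\smallskip

\noindent Neither the field nor the dimension is prescribed, and each property implies the next one. We study these properties for the finitely generated (FG) subgroups of $\Cr_2(\Q)$, the group of birational transformations of the plane.

Cerveau and D\'eserti \cite{CD} proved that the complex plane Cremona group is not linear. Cornulier \cite{Co} gave a nonlinear FG subgroup of $\Cr_2(\Q)$, and Mathieu \cite{M} found one inside $\Aut\,\Q^2$. As Mathieu's example shows, nonlinearity does not separate birational transformations from automorphisms. Moreover the theorems of Malcev and Selberg do not need linearity: by Bass and Lubotzky \cite{BL}, any regular FG group is residually finite and virtually torsion free. So one is led to ask

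\smallskip
\centerline{\it is every FG subgroup of the plane Cremona group regular?}
\smallskip

\noindent This is an instance of Popov's question (Q1) in \cite{Pop}. A positive answer would prove that these subgroups are residually finite, which is a question of Cantat, see \cite{Co}. We show that the answer is negative. Let $\Gamma\subset\Cr_2(\Q)$ be generated by
$$s:(x,y)\mapsto(x+1,y),\qquad \tau:(x,y)\mapsto(y,x),\qquad m:(x,y)\mapsto(x,xy).$$

\begin{MainA} For any algebraic scheme $X$ and any group morphism $\Gamma\to\Aut\,X$, the image of $s$ has finite order. In particular $\Gamma$ is not regular.
\end{MainA}

This should not be confused with the fact that some subgroups of $\Cr_2(\Q)$ cannot be made regular on a birational model of the plane. In Theorem A, $X$ has any dimension and need not be related to the plane. It may be nonproper, singular or nonreduced.

The closest results we know are the following. For $K$ algebraically closed, $\Cr_2(K)$ has no nontrivial linear representation \cite{Co}, and it is not isomorphic to the automorphism group of an affine variety \cite{R}. Theorem A implies that every morphism from this group to any $\Aut\,X$ is trivial, see Corollary A.1. For FG groups, Cantat and Xie \cite{CX} obtain lower bounds on the dimension of a faithful action. Here all dimensions are excluded.

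Our second result separates regular groups from polynomial ones. Let $H$ be the solvable group of automorphisms of the surface $\{x\neq0\}$ generated by $(2x,y)$, $(x,xy)$ and $(x,y+1)$.

\begin{MainB} If $H$ acts faithfully on a geometrically irreducible variety $X$, then the Euler characteristic of $X$ is zero. In particular $H$ is regular but not polynomial.
\end{MainB}

Derksen, Kutzschebauch and Winkelmann \cite{DKW} proved that the full automorphism group of a two-dimensional torus over an algebraically closed field embeds in no group $\Aut\,K^N$. Theorem B provides a FG example. Together with Mathieu's example, our theorems show that the three inclusions

\smallskip
\centerline{$\{$linear$\}\subset\{$polynomial$\}\subset\{$regular$\}\subset\{$all$\}$}
\smallskip

\noindent between classes of FG subgroups of $\Cr_2(\Q)$ are strict.

We do not decide whether $\Gamma$ is residually finite. Theorem A only shows that this cannot be proved by an embedding in some $\Aut\,X$. Actions in positive characteristic are not considered.

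The proof of Theorem A occupies Sections 1 to 5. Section 1 lists some relations in $\Gamma$. In Section 2, an action on $X$ is converted into $p$-adic vector fields, by the method of Bell \cite{Be}, Poonen \cite{Poo} and Cantat and Xie \cite{CX}. In Section 3 we attach to each $p$-adic point of $X$ a finite spectrum, which plays the role of the coordinate $x$. The idea of recognizing a ring from its affine group goes back to Borel and Tits \cite{BT}, and it is used for linear representations in \cite{M}.

The key step is Section 4, where it is shown that the elements of the spectrum can be moved independently. Hence some point has a spectrum consisting of algebraic numbers. This property is expressed by the stabilizer of the point, so it survives a change of prime, and a prime which splits these numbers gives a contradiction in Section 5. Theorem B is proved in Section 6.

\section{The Group $\Gamma$}

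In this section we fix the notation and collect the relations to be used. The product in $\Gamma$ is the composition of maps.

\sub{1.1 Some elements of $\Gamma$}
Let $U\subset\Q(x)^*$ be the group generated by the polynomials $x+n$, $n\in\Z$. Its additive span is the ring
$$R=\Z\big[x,\ (x+n)^{-1}\ (n\in\Z)\big].$$
For $a\in U$ and $f\in R$, set
$$m_a=(x,\,a(x)y),\qquad u_f=(x,\,y+f(x)),\qquad u=u_1 .$$
We have $u=\tau s\tau$, $m_{x+n}=s^{-n}ms^n$ and
\begin{equation}\label{conj}
m_a\,u_f\,m_a^{-1}=u_{af},\qquad s\,u_{f(x)}\,s^{-1}=u_{f(x-1)}.
\end{equation}
Hence all $m_a$ and all $u_f$ belong to $\Gamma$.

The maps $m$ and $\tau$ generate the group $\GL(2,\Z)$ of monomial transformations, which contains $\iota=(x,1/y)$. Thus $\Gamma$ also contains
$$d=\tau u_x\tau=(x+y,\,y)\qquad\text{and}\qquad v=\iota u\iota=\Big(x,\,\frac{y}{1+y}\Big).$$

\sub{1.2 Relations involving $d$}

\begin{lemma}\label{relations} For all integers $n$ and $k$, we have

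(i) $sd=ds$ and $u^{-n}du^n=ds^n$,

(ii) $m_{x+n}^{-1}\,d^k\,m_{x+n}=(m^{-1}d^km)\,(v^{-k}d^{nk}v^k)$.
\end{lemma}

\begin{proof} Assertion (i) is clear. For (ii), one computes
$$m_{x+n}^{-1}\,d^k\,m_{x+n}=\Big(x(1+ky)+nky,\ \frac{y}{1+ky}\Big),$$
$$v^{-k}d^{nk}v^k=\Big(x+\frac{nky}{1+ky},\ y\Big).$$
The case $n=0$ of the first formula gives $m^{-1}d^km$, and the identity follows.
\end{proof}

\section{The $p$-adic Logarithm of an Automorphism}

Until Section 5.1 included, $K$ is algebraically closed and $\Gamma$ acts on a smooth algebraic scheme $X$ of pure dimension $N$, possibly disconnected. Sections 2.1 to 2.3 are standard, see \cite{CX}.

\sub{2.1 Models}
Since $\Gamma$ is FG, there are a FG subring $A\subset K$ and a smooth separated $A$-scheme $\X$ of finite type, with $\X_K=X$, to which the generators and their inverses extend. The relations of $\Gamma$ hold on $\X$, because $\X$ is flat and separated over $A$. We enlarge $A$ so that each connected component of $X$ contains a point of $\X(A)$. Recall the

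\begin{Cassels}\cite{Ca} A FG domain of characteristic zero embeds in $\Z_p$ for infinitely many primes $p$.
\end{Cassels}

\noindent Choose any embedding $A\subset\Z_p$ with $p$ odd, and set $Y=\X(\Z_p)$.

\sub{2.2 Balls}
The fibers of the reduction map $Y\to\X(\F_p)$ will be called the {\it balls}. There are finitely many of them. The completed local ring of $\X_{\Z_p}$ at a point of $\X(\F_p)$ has the form $\Z_p[[t_1,\dots,t_N]]$, and the coordinates $w_i=t_i/p$ identify the corresponding ball with $\Z_p^N$. They also identify each tangent space $T_zY$ with $\Q_p^N$.

Let $\Z_p\langle w\rangle$ be the ring of power series whose coefficients lie in $\Z_p$ and tend to zero, with the sup norm on coefficients. An element of $\Gamma$ maps each ball to a ball by $N$ series of $\Z_p\langle w\rangle$, and these series are affine modulo $p$. So the elements which preserve every ball and are congruent to the identity modulo $p$ form a normal subgroup of $\Gamma$, of some finite index $e$.

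\begin{Poonen}\cite{Poo} Let $p$ be odd and let $F\in\Z_p\langle w\rangle^N$ satisfy $F\equiv w$ modulo $p$. There is $G\in\Z_p\langle w,n\rangle^N$ such that $G(w,n)$ is the $n$-th iterate of $F$ for every integer $n\geq0$.
\end{Poonen}

\sub{2.3 The logarithm}
In the limits below, $k$ is a positive multiple of $e$ which tends $p$-adically to $0$. For $\gamma\in\Gamma$, the theorem applied to $\gamma^e$ gives, on each ball,
$$\gamma^k=\id+k\log\gamma+O(k^2)$$
for a unique analytic vector field $\log\gamma$ on $Y$. Moreover
\begin{equation}\label{bounded}
e\log\gamma\in\Z_p\langle w\rangle^N\quad\text{on each ball.}
\end{equation}
For a locally analytic function $\phi$, we have $(\log\gamma)\phi=\lim\,(\phi\circ\gamma^k-\phi)/k$. We write $g^*Z$ for the pullback of a vector field $Z$ by $g\in\Gamma$, so that $(g^*Z)(\phi\circ g)=(Z\phi)\circ g$.

\begin{lemma}\label{log} Let $g,\gamma,\gamma'\in\Gamma$.

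(i) We have $\log(g^{-1}\gamma g)=g^*\log\gamma$.

(ii) We have $\gamma^k\,g^{-k}\gamma'^kg^k=\id+k(\log\gamma+\log\gamma')+O(k^2)$. In particular $\log$ is additive on commutative subgroups.

(iii) For $Z=\log\gamma'$, we have $(\gamma^k)^*Z=Z+k\,[\log\gamma,Z]+O(k^2)$.

(iv) The field $\log\gamma$ vanishes at $z\in Y$ iff $z$ is a periodic point of $\gamma$.

(v) If $\log\gamma=0$, then $\gamma^e$ acts trivially on $X$.
\end{lemma}

\begin{proof} The first three assertions follow from Taylor's formula
$F(w+\epsilon)=F(w)+\mathrm{d}F(w)\,\epsilon+O(\|\epsilon\|^2)$, valid for $F,\epsilon\in\Z_p\langle w\rangle^N$.

If $z$ is periodic, then $\gamma^kz=z$ along a sequence $k\to0$, so $\log\gamma$ vanishes at $z$. Conversely, assume that it does, and let $G$ interpolate the iterates of $\gamma^e$. For an integer $n\geq0$, the derivative of $G(z,\cdot)$ at $n$ is the image of $e\log\gamma(z)$ by the differential of $\gamma^{en}$, hence it is zero. So the series $G(z,\cdot)$ is constant and $\gamma^ez=z$. This proves (iv).

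If $\log\gamma=0$, then $\gamma^e$ is the identity on $Y$. Therefore it acts trivially on the completed local ring of $X$ at each point of $\X(A)$. As these points meet all the components of $X$, (v) follows.
\end{proof}

\sub{2.4 The vector fields $\xi(f)$, $S$ and $D_a$}
For $f\in R$ and $a\in U$, set
$$\xi(f)=\log u_f,\qquad S=\log s,\qquad D=\log d,\qquad D_a=m_a^*D .$$
The map $\xi$ is additive, and we extend it linearly to $R_p=R\otimes\Q_p$. By (\ref{conj}) we have
\begin{equation}\label{pull}
m_a^*\,\xi(f)=\xi(f/a).
\end{equation}
For the birational action on the plane, the corresponding fields are $\xi(f)=f\partial_y$, $S=\partial_x$ and $D_a=ay\,\partial_x-a'y^2\partial_y$. The following relations between them remain true on $Y$.

\begin{lemma}\label{fields} (i) We have $[\xi(1),D]=S$ and $[S,D]=0$.

(ii) For $a\in U$, we have $[D_a,[D_a,\xi(1/a)]]=0$.

(iii) For $n\in\Z$, we have $D_{x+n}=D_x+nD$.
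\end{lemma}

\begin{proof} By Lemma \ref{relations}(i), we have $(u^n)^*D=D+nS$ and $(s^n)^*D=D$. Thus (i) follows from Lemma \ref{log}(iii). It implies $[D,[D,\xi(1)]]=0$, and (ii) is the pullback of this identity by $m_a$. For (iii), compare the terms of order $k$ in Lemma \ref{relations}(ii), using Lemma \ref{log}(ii).
\end{proof}

\section{The Spectrum of a Point}

In this section we show that the value of $\xi(f)$ at a point depends only on the class of $f$ modulo some nonzero polynomial.

\sub{3.1 The polynomial $P_z$}
For $z\in Y$, let $\lambda_z:R_p\to\Q_p^N$ be the linear map $f\mapsto\xi(f)(z)$. Consider the ideal
$$I_z=\{h\in\Q_p[x]\ \vert\ \lambda_z(hR_p)=0\}.$$

\begin{lemma}\label{finite} The codimension of $I_z$ in $\Q_p[x]$ is at most $N^2+N$.
\end{lemma}

\begin{proof} Set $c=N^2+N$ and suppose that the codimension exceeds $c$. Then there are an integer $r$ and elements $f_1,\dots,f_l\in R$ such that the linear map
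$$\Lambda:h\mapsto(\lambda_z(hf_1),\dots,\lambda_z(hf_l))$$
has rank $>c$ on the polynomials of degree $<r$. Let $C$ be the image of the map
$$M_N(\Z_p)\times Y\to(\Q_p^N)^l,\qquad (J,z')\mapsto(J\lambda_{z'}(f_1),\dots,J\lambda_{z'}(f_l)).$$
This map is Lipschitz, and its source is a finite union of copies of $\Z_p^c$. So $C$ is compact, and it is covered by $O(p^{jc})$ sets of diameter $\leq p^{-j}$ when $j\to\infty$.

Let $a=(x+n_1)\cdots(x+n_r)$, with $n_i\in\Z$. By (\ref{pull}), we have $\lambda_z(af)=J\lambda_{z'}(f)$, where $z'=m_a^{-1}z$ and $J\in M_N(\Z_p)$ is the jacobian matrix of $m_a$ at $z'$. Thus $\Lambda(a)\in C$. By density, this still holds when the $n_i$ lie in $\Z_p$.

The polynomials obtained in this way contain a nonempty open subset of the affine space of monic polynomials of degree $r$. Hence $C$ contains a nonempty open subset of an affine subspace of dimension $>c$. This contradicts the covering estimate.
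\end{proof}

Let $P_z$ be the monic generator of $I_z$. The set of its roots in $\overline{\Q}_p$ is called the {\it spectrum} of $z$. Note that $P_z=1$ iff $\lambda_z=0$.

\begin{lemma}\label{equiv} The spectrum contains no element of $\Z$. Moreover, for $f\in R$ and $a\in U$, we have
$$P_{u_fz}=P_{m_az}=P_z\qquad\text{and}\qquad P_{sz}(x)=P_z(x-1).$$
\end{lemma}

\begin{proof} If $P_z=(x+n)h$ with $n\in\Z$, then $hR_p=P_zR_p$, so $h\in I_z$, which is impossible. By (\ref{conj}), the differentials at $z$ of $u_f$, $m_a$ and $s$ send $\lambda_z(h)$ to $\lambda_{u_fz}(h)$, $\lambda_{m_az}(ah)$ and $\lambda_{sz}(h(x-1))$ respectively. The formulas follow.
\end{proof}

\sub{3.2 Root functions}
From here to the end of Section 4, we assume that $\xi(1)\neq0$. Then the maximum $\delta$ of $\deg P_z$ on $Y$ is positive. Among the points with $\deg P_z=\delta$, let $\Omega$ be the set of those whose spectrum has the largest cardinality, say $\nu$. By Lemma \ref{equiv}, $\Omega$ is invariant by $s$, by the $m_a$ and by the $u_f$.

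\begin{lemma}\label{roots} The set $\Omega$ is open. Each of its points has a neighborhood $V$ on which
$$P_z=\prod_{1\leq i\leq\nu}(x-\alpha_i(z))^{\mu_i},$$
where the $\mu_i$ are constant, and the $\alpha_i$ are analytic functions from $V$ to a finite extension $L$ of $\Q_p$, with pairwise distinct values.
\end{lemma}

\begin{proof} The degree of $P_z$ is the rank of the linear map $h\mapsto(\lambda_z(hf))_{f\in R}$, whose entries are analytic in $z$. So the set where it equals $\delta$ is open. On this set the images of $1,x,\dots,x^{\delta-1}$ are independent, and the coefficients of $P_z$ are locally analytic by Cramer's rule.

The number of distinct roots is lower semicontinuous, hence $\Omega$ is open. On $\Omega$, the monic gcd of $P_z$ and of its derivative has constant degree $\delta-\nu$. It is therefore given by a fixed subresultant, and it is locally analytic in $z$. So is the squarefree part of $P_z$. The implicit function theorem provides the $\alpha_i$, and the multiplicities are locally constant by continuity.
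\end{proof}

A {\it root function} is a locally analytic function $\alpha$, from an open subset of $\Omega$ to a finite extension of $\Q_p$, such that $P_z(\alpha(z))=0$ for all $z$. Locally, it is one of the $\alpha_i$. By Lemma \ref{equiv}, $\alpha\circ m^j$ is again a root function for every $j\in\Z$.

\begin{lemma}\label{first} Any root function satisfies $\xi(f)\alpha=0$ and $S\alpha=1$.
\end{lemma}

\begin{proof} By Lemma \ref{equiv}, $\alpha(u_f^kz)$ and $\alpha(s^kz)-k$ are roots of $P_z$. They tend to $\alpha(z)$, so they are equal to $\alpha(z)$ for $k$ close to $0$.
\end{proof}

\section{Moving the Spectrum}

The elements used in Section 3 only translate the spectrum as a whole. Using $d$, we now show that the root functions are independent.

\sub{4.1 The poles of a resolvent}

\begin{lemma}\label{pole} Any root function satisfies $D_x\alpha=\alpha\cdot D\alpha$.
\end{lemma}

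\begin{proof} We work on a neighborhood $V$ as in Lemma \ref{roots}, where $\alpha$ is one of the $\alpha_i$. Let $\mu\geq1$ be its multiplicity. Scalars are extended to $L$.

\smallskip\noindent{\it Step 1: the field $\xi(1/(x-t))$ as a rational function of $t$.}
Set
$$G_z(x,t)=\frac{P_z(t)-P_z(x)}{x-t}\qquad\text{and}\qquad
\Xi_t(z)=\frac{\lambda_z(G_z(\cdot,t))}{P_z(t)}.$$
Since $G_z$ is a polynomial, $\Xi_t$ is a vector field on $V$ which depends rationally on the parameter $t$. For $t\in\Z$ we have $P_z(t)\neq0$, and $1/(x-t)\equiv G_z(x,t)/P_z(t)$ modulo $P_zR_p$. Therefore
$$\Xi_t=\xi\Big(\frac1{x-t}\Big)\quad\text{on $V$, for all $t\in\Z$.}$$

We claim that the numerator of $\Xi_t(z)$ does not vanish at $t=\alpha(z)$. Indeed $h=G_z(\cdot,\alpha(z))$ is the polynomial $-P_z/(x-\alpha(z))$. Set $R_L=R\otimes L$. As $\alpha(z)\notin\Z$, we have $R_L=L\oplus(x-\alpha(z))R_L$, hence $hR_L=Lh+P_zR_L$. If $\lambda_z(h)$ were zero, $h$ would lie in $I_z\otimes L$. This is impossible since $\deg h<\deg P_z$, and the claim is proved.

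Consequently we can write
$$\Xi_t=(t-\alpha)^{-\mu}Z_t,$$
where $Z_t(z)$ is analytic in $(z,t)$ near the graph $t=\alpha(z)$, and vanishes nowhere on this graph.

\smallskip\noindent{\it Step 2: the pole of highest order.}
Set $E_t=D_x-tD$. For $t\in\Z$, Lemma \ref{fields}(iii) gives $E_t=D_{x-t}$, and Lemma \ref{fields}(ii) gives
$$[E_t,[E_t,\Xi_t]]=0.$$
At a given point $z$, the left side is a rational function of $t$. Since it vanishes on $\Z$, it vanishes identically.

On the other hand, $E_t$ is polynomial in $t$, and it only differentiates the variable $z$. So Leibniz's rule gives
$$[E_t,[E_t,\Xi_t]]=\mu(\mu+1)\,\frac{(E_t\alpha)^2}{(t-\alpha)^{\mu+2}}\,Z_t+O\Big(\frac1{(t-\alpha)^{\mu+1}}\Big).$$
It follows that $E_t\alpha=D_x\alpha-t\,D\alpha$ vanishes for $t=\alpha$.
\end{proof}

\sub{4.2 Independence of the root functions}

\begin{lemma}\label{vander} For any root function $\alpha$ and any $j\geq0$, we have
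$$[\xi(x^j),D]\,\alpha=\alpha^j.$$
\end{lemma}

\begin{proof} For $i\in\Z$, apply Lemmas \ref{first} and \ref{pole} to the root function $\alpha\circ m^{-i}$, and compose with $m^i$. We get
$$\big((m^i)^*S\big)\alpha=1\qquad\text{and}\qquad D_{x^{i+1}}\alpha=\alpha\cdot D_{x^i}\alpha .$$
The second formula yields $D\alpha=\alpha^j\,D_{x^{-j}}\alpha$. The pullback of $[\xi(1),D]=S$ by $m^{-j}$ is
$$[\xi(x^j),D_{x^{-j}}]=(m^{-j})^*S.$$
Since $\xi(x^j)\alpha=0$, it shows that $\xi(x^j)(D_{x^{-j}}\alpha)=1$. Therefore
$$[\xi(x^j),D]\,\alpha=\xi(x^j)\big(\alpha^j\,D_{x^{-j}}\alpha\big)=\alpha^j.\qedhere$$
\end{proof}

\begin{lemma}\label{special} There are a point $z\in Y$ and a monic polynomial $Q\in\Q[x]$ such that $\lambda_z\neq0$ and $\lambda_z(QR)=0$.
\end{lemma}

\begin{proof} Let $V$ and $\alpha_1,\dots,\alpha_\nu$ be as in Lemma \ref{roots}. By Lemma \ref{vander}, the values of the forms $\mathrm{d}\alpha_i$ on the fields $[\xi(x^j),D]$, for $0\leq j<\nu$, form the Vandermonde matrix $(\alpha_i^j)$. It is invertible, so these forms are independent over $L$ at each point of $V$.

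The map from distinct roots to coefficients has an invertible differential. Hence $z\mapsto\prod_i(x-\alpha_i(z))$ is a submersion from $V$ to the affine space of monic polynomials of degree $\nu$ over $\Q_p$. Its image is open, so it contains some $Q_0\in\Q[x]$.

Let $z$ be a preimage of $Q_0$ and set $Q=Q_0^{\delta}$. Then $P_z\neq1$ and $P_z$ divides $Q$, as required.
\end{proof}

\section{Nonregularity of $\Gamma$}

Sections 3 and 4 only used the analytic action on $Y$. We now use that it comes from an algebraic action, which can be examined at another prime.

\sub{5.1 Change of prime}

\begin{lemma}\label{smooth} The automorphism $u$ of $X$ has finite order.
\end{lemma}

\begin{proof} Assume otherwise. Then $\xi(1)\neq0$ by Lemma \ref{log}(v), so Lemma \ref{special} provides $z$ and $Q$. Let $c>0$ be an integer with $cQ\in\Z[x]$, and set
$$\Pi=\{f\in R\ \vert\ z\text{ is a periodic point of }u_f\}.$$
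By Lemma \ref{log}(iv), $\Pi$ is the kernel of $\lambda_z$ in $R$. Thus
$$cQR\subset\Pi\neq R.$$

The point $z\in\X(\Z_p)$ is defined over a FG subring of $\Z_p$ containing $A$. Adjoin to it the roots of $Q$, and let $A'\subset\overline{\Q}_p$ be the resulting FG domain. By the Lech--Cassels Theorem, $A'$ embeds in $\Z_\ell$ for some odd prime $\ell$.

Let $z'\in\X(\Z_\ell)$ be the image of $z\in\X(A')$. We apply Section 2 to the embedding $A\subset\Z_\ell$. Let $\lambda':R\otimes\Q_\ell\to\Q_\ell^N$ be the linear map which sends $f\in R$ to the value at $z'$ of the $\ell$-adic field $\log u_f$.

Since $\X$ is separated, $\X(A')$ injects in both $\X(\overline{\Q}_p)$ and $\X(\Z_\ell)$. So $z$ and $z'$ have the same stabilizer in $\Gamma$. By Lemma \ref{log}(iv), $\Pi$ is also the kernel of $\lambda'$ in $R$. Hence $\lambda'(QR)=0$, and the $\Z_\ell$-module $M=\lambda'(R\otimes\Z_\ell)$ is not zero. By (\ref{bounded}), $M$ is bounded, so it is finitely generated.

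Now $Q=\prod_i(x-\beta_i)$ with $\beta_i\in\Z_\ell$. Choose integers $n_i\equiv\beta_i$ modulo $\ell$, and set $a=\prod_i(x-n_i)$. Then $a$ is invertible in $R$, and $a=Q+\ell h$ for some $h\in\Z_\ell[x]$. For any $f\in R$ we get
$$\lambda'(f)=\lambda'(Qf/a)+\ell\,\lambda'(hf/a)=\ell\,\lambda'(hf/a).$$
Therefore $M=\ell M$, which contradicts Nakayama's lemma.
\end{proof}

\sub{5.2 Proof of Theorem A}

\begin{MainA} For any algebraic scheme $X$ and any group morphism $\Gamma\to\Aut\,X$, the image of $s$ has finite order.
\end{MainA}

\begin{proof} We may assume that $K$ is algebraically closed. Since $s$ and $u$ are conjugate, it is enough to consider $u$.

\smallskip\noindent{\it Step 1: reduced schemes.}
The smooth locus of $X$ is a dense open set, and it is a finite union of $\Gamma$-invariant open sets of pure dimension. By Lemma \ref{smooth}, some positive power of $u$ is trivial on each of them, hence on $X$.

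\smallskip\noindent{\it Step 2: arbitrary schemes.}
Apply Step 1 to the reduced scheme underlying the tangent scheme $\mathrm{Spec}_X\,\mathrm{Sym}\,\Omega^1_X$. We obtain $n\geq1$ such that $u^n$ fixes all the closed points of $X$ and all their Zariski tangent vectors.

The permutations of the homogeneous coordinates of the plane are monomial maps. So the six elementary matrices $E_{ij}\in\PGL(3,\Q)$ belong to $\Gamma$, and they are conjugate to $u$ in $\Gamma$. Let $\Delta$ be the group generated by the $E_{ij}^n$. For distinct $i,j,l$ we have $[E_{il}^n,E_{lj}^n]=E_{ij}^{n^2}$, hence the abelianization of $\Delta$ is finite.

Let $z$ be a closed point, with maximal ideal ${\bf m}_z$, and let $r\geq1$. The group $\Delta$ fixes $z$ and acts trivially on ${\bf m}_z/{\bf m}_z^2$. Its image in $\GL(\Ol_z/{\bf m}_z^r)$ is therefore unitriangular. This image is a FG torsion free nilpotent group with finite abelianization, so it is trivial. By Krull's theorem, $u^n$ acts trivially on every $\Ol_z$, hence on $X$.
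\end{proof}

\sub{5.3 Two consequences}

\begin{CorA1} Let $F$ be a field of characteristic zero and let $X$ be an algebraic scheme. Any group morphism $\Cr_2(F)\to\Aut\,X$ is trivial on $\PSL(3,F)$. If $F$ is algebraically closed, the morphism is trivial.
\end{CorA1}

\begin{proof} By Theorem A the kernel meets the simple group $\PSL(3,F)$ nontrivially, so it contains it. If $F$ is algebraically closed, the Noether--Castelnuovo theorem states that $\Cr_2(F)$ is generated by $\PGL(3,F)=\PSL(3,F)$ and by $(1/x,1/y)$. The last map is conjugate to the linear map $(-x,-y)$, so it lies in the kernel as well.
\end{proof}

\begin{CorA2} Let $G$ be a group of birational transformations of an irreducible variety over $K$. If $G$ has Kazhdan's property (T), it contains no subgroup isomorphic to $\Gamma$.
\end{CorA2}

\begin{proof} Property (T) implies property FW. By Lonjou and Urech \cite{LU}, a group of birational transformations with property FW is conjugate to a group of automorphisms of a birational model. So $G$ and its subgroups are regular.
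\end{proof}

\section{A Regular Group which is not Polynomial}

This section, which is independent of the previous ones, contains the proof of Theorem B. Finite Heisenberg groups are a classical obstruction to embeddings, see \cite{Bi} and \cite{CD}. A FG regular group cannot contain arbitrarily large ones \cite{BL}, so we look for them in its reductions modulo $p$.

\sub{6.1 The group $H$}
Recall that $H$ is generated by $b=(2x,y)$, $m=(x,xy)$ and $u=(x,y+1)$. The commutator
$$h=b^{-1}m\,b\,m^{-1}=(x,2y)$$
commutes with $b$ and $m$, so $b$ and $m$ generate a nilpotent group. Moreover we have $huh^{-1}=u^2$.

\sub{6.2 Automorphisms of finite local rings}

\begin{lemma}\label{local} Let $B$ be a finite local ring, with maximal ideal ${\bf m}$ and residue field $\kappa$ of characteristic $p$.

(i) The automorphisms of $B$ which are trivial on $\kappa$ and on ${\bf m}/{\bf m}^2$ form a $p$-group.

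(ii) Let $\ell\neq p$ be a prime with $\ell>\dim_\kappa{\bf m}/{\bf m}^2$. Any $\ell$-group of automorphisms of $B$ which is trivial on $\kappa$ is commutative.
\end{lemma}

\begin{proof} The automorphisms in (i) are trivial on all the quotients ${\bf m}^i/{\bf m}^{i+1}$ of a filtration of the additive $p$-group $B$, which proves (i). Hence the group in (ii) embeds in $\GL({\bf m}/{\bf m}^2)$. Over $\overline\kappa$ this representation is semisimple, and the dimensions of its simple factors are powers of $\ell$. So they are equal to $1$.
\end{proof}

\sub{6.3 Proof of Theorem B}
Let $\chi$ be the Euler characteristic of $X$, defined by the \'etale cohomology with compact support over $\overline K$. Assume that $H$ acts faithfully on $X$ and that $\chi\neq0$.

\smallskip\noindent{\it Step 1: choice of two primes.}
The action extends to a flat, separated and integral model $\X$ of finite type over a FG subring $A\subset K$. By constructibility, after localizing $A$ we can assume that all the geometric fibers have Euler characteristic $\chi$. Since $\X$ is of finite type over $\Z$, the dimensions of the spaces ${\bf m}_z/{\bf m}_z^2$ at its closed points are bounded by some integer $c$.

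Only finitely many primes are invertible in $A$. Let $\ell$ be a prime larger than all of them, and larger than $c$ and $|\chi|$. Let $p$ be a prime divisor of $2^\ell-1$. Then $2$ has order $\ell$ modulo $p$, so $p>\ell$, and $A$ has a residue field $\F_q$ of characteristic $p$.

Choose $r\geq1$ such that the $r$-th power of Frobenius acts trivially modulo $\ell$ on stable lattices in the $\ell$-adic cohomology groups with compact support of the fiber over $\F_q$. Set $\Sigma=\X(\F_{q^r})$. By Grothendieck's trace formula, $|\Sigma|\equiv\chi$ modulo $\ell$, so $|\Sigma|$ is prime to $\ell$. (For the affine space, this simply says that $\ell$ does not divide $q^{rN}$.)

\smallskip\noindent{\it Step 2: a finite quotient of $H$.}
Let $z_1,\dots,z_l$ be the closed points of $\X$ underlying $\Sigma$. Some positive power $u_0$ of $u$ acts trivially on $\Sigma$ and on the spaces ${\bf m}_{z_i}/{\bf m}_{z_i}^2$. It is a nontrivial automorphism of the integral scheme $\X$. By Krull's theorem, there is $j\geq2$ such that $u_0$ acts nontrivially on each ring $B_i=\Ol_{z_i}/{\bf m}_{z_i}^j$. Its order on $B_i$ is a power of $p$, by Lemma \ref{local}(i).

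The group $H$ acts on $\Sigma$ and on $\prod_iB_i$ through a finite quotient. In this quotient $b$ and $m$ generate a nilpotent group, which is the product of its Sylow subgroups. Let $W$ be its Sylow $\ell$-subgroup. The component of $h$ in $W$ is a commutator of elements of $W$, and it is the image of $h^n$ for some positive integer $n\equiv1$ modulo $\ell$.

\smallskip\noindent{\it Step 3: end of the proof.}
Since $|\Sigma|$ is prime to $\ell$, $W$ fixes a point of $\Sigma$. So it acts on the corresponding ring $B_i$, trivially on its residue field. By Lemma \ref{local}(ii), $h^n$ acts trivially on $B_i$.

The relation $h^nu_0h^{-n}=u_0^{2^n}$ then shows that $u_0^{2^n-1}$ acts trivially on $B_i$. But $2^n-1\equiv1$ modulo $p$, whereas the order of $u_0$ on $B_i$ is a nontrivial power of $p$. This contradiction proves that $\chi=0$. As the affine space has Euler characteristic $1$, the group $H$ is not polynomial. \qed

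\end{document}
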